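\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercly}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cly}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\G{\Gamma}
\def\La{\Lambda}
\def\Aut{{\rm Aut}}
\def\Mod{{\rm Mod}}
\def\wY{\widetilde Y}

\begin{document}

\title[Subgroups of polygon products]{Subgroups of polygon products\\
and decision problems in braid and Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the subgroups of polygon products, that is, graph products of groups over a cycle.
We prove that every finitely presented group is virtually the quotient, by a finitely
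generated normal subgroup, of a hyperbolic subgroup of the right-angled Artin group
$A(C_n)$, for each cycle $C_n$ of length $n\ge 5$. It follows that the braid group $B_4$
and the group $\Aut(F_2)$ have finitely generated subgroups with unsolvable membership and
conjugacy problems, and that an Artin group has solvable membership problem if and only if
it is coherent. We obtain finitely presented subgroups with unsolvable membership and
conjugacy problems in $A(C_5)\times F_2$, in $B_6$, and in the mapping class group of each
closed orientable surface of genus at least~3. The proofs rest on an embedding theorem for
the fundamental groups of negatively curved polygonal complexes.
\end{abstract}

\subjclass[2020]{20F10, 20F36, 20F65, 20F67, 20E07}
\keywords{membership problem, braid group, Artin group, graph product, subdirect product,
Rips construction}

\maketitle

The subgroups of a direct product of free groups present two faces. The finitely generated
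ones are intractable: $F_2\times F_2$ contains examples with unsolvable membership problem
\cite{mih} and unsolvable conjugacy problem \cite{miller}. The finitely presented ones are
tame: Bridson and Miller \cite{BM} solved both problems for the finitely presented subgroups
of any direct product of free and surface groups, and the structure theory behind their
solution has since been taken much further \cite{BHMS,CS}. One would like to know how much of
the wildness is due to the direct product, and how far the tameness extends.

There is a natural setting in which to test both questions. The {\em polygon product} of
groups $G_1,\dots,G_n$ is the quotient $\Pi(G_1,\dots,G_n)$ of their free product obtained by
making $G_i$ commute with $G_{i+1}$, with indices taken mod $n$. When each $G_i$ is infinite
cyclic this is the right-angled Artin group $A(C_n)$ of a cycle of length $n$. Thus
$A(C_4)=F_2\times F_2$. For $n\ge5$ the group $A(C_n)$ does not contain $F_2\times F_2$
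\cite{kambites}, and the polygon product of groups of order 2 is virtually a surface group.

Kapovich, Weidmann and Miasnikov \cite{KWM} solved the membership problem in the right-angled
Artin groups whose graphs have no induced cycle of length at least 4. The groups $A(C_n)$ with
$n\ge5$ were left undecided. There is a parallel and older gap for braid groups. Makanina
\cite{makanina} used $F_2\times F_2$ to prove that the membership problem in $B_n$ is
unsolvable when $n\ge5$, and it is solvable when $n\le 3$. But $B_4$ does not contain
$F_2\times F_2$ \cite{akimenkov}. The corresponding questions about sub{\em monoids} were
settled by Lohrey and Steinberg \cite{LS} and by Gray and Nyberg-Brodda \cite{GN}. To our
knowledge the questions about subgroups have remained open.

\smallskip

We shall answer them by showing that the Rips construction \cite{rips} can be carried out
inside each polygon product of sufficiently large groups.

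\begin{letterthm}\label{t:rips}
Let $n\ge5$ and let $Q$ be a finitely presented group. There is a short exact sequence
$$1\to N\to H\to Q_0\to 1$$
in which $N$ is finitely generated, $Q_0$ has finite index in $Q$, and $H$ is a torsion-free
hyperbolic subgroup of $A(C_n)$. Moreover, there is an integer $q$ such that $H$ embeds in
$\Pi(G_1,\dots,G_n)$ whenever each $G_i$ has at least $q$ elements.
\end{letterthm}

Haglund and Wise \cite{HW} gave a Rips construction whose output virtually embeds in some
right-angled Artin group. The point of Theorem \ref{t:rips} is that the ambient group is
prescribed in advance, and can be any of the minimal examples. In Section \ref{s:decide} we
deduce:

\begin{lettercly}\label{c:braid}
Each of the following groups has a finitely generated subgroup whose membership problem and
conjugacy problem are both unsolvable:
\begin{enumerate}
\item $A(C_n)$, for every $n\ge5$;
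\item the braid group $B_4$;
\item $\Aut(F_2)$;
\item the mapping class group of the orientable surface of genus $g$ with $p$ punctures,
whenever $3g+p\ge5$.
\end{enumerate}
\end{lettercly}

The mapping class groups with $3g+p\le4$ are virtually free, so (4) is sharp. We also obtain a
complete answer for Artin groups, right-angled or not. Recall that a group is {\em coherent}
if its finitely generated subgroups are finitely presented.

\begin{letterthm}\label{t:artin}
The following conditions on a finitely generated Artin group $A$ are equivalent:
\begin{enumerate}
\item every finitely generated subgroup of $A$ has solvable membership problem;
\item the uniform membership problem in $A$ is solvable;
\item $A$ is coherent;
\item $A$ contains none of the groups $A(C_n)$ with $n\ge4$.
\end{enumerate}
\end{letterthm}

In Section \ref{s:fp} we return to finitely presented subdirect products. Bridson
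\cite{bridson13} showed that the theorem of \cite{BM} quoted above fails in certain large
right-angled Artin groups, and hence in mapping class groups of sufficiently high genus.
We show that it fails as soon as one factor of $F_2\times F_2$ is replaced by the group of a
pentagon.

\begin{letterthm}\label{t:fp}
For every $n\ge5$, the group $A(C_n)\times F_2$ has a finitely presented subgroup whose
membership problem and conjugacy problem are both unsolvable. So do the braid group $B_6$, the
group $\Aut(F_4)$, and the mapping class group of every closed orientable surface of genus at
least $3$.
\end{letterthm}

All of these results come from the following embedding theorem, which is proved in Section
\ref{s:embed}. An {\em $n$-gonal complex} is a 2-complex built from $n$-gons, with its edges
coloured $1,\dots,n$ in cyclic order around each polygon, in which no two polygons share two
consecutive edges. (A formal definition is given in Section \ref{s:general}.) No further
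condition is placed on the links of vertices.

\begin{letterthm}\label{t:embed}
Let $Y$ be a compact $n$-gonal complex, where $n\ge5$. There are a subgroup $H$ of finite index
in $\pi_1Y$ and an integer $q$ such that $H$ embeds in $\Pi(G_1,\dots,G_n)$ whenever each $G_i$
has at least $q$ elements. In particular $H$ embeds in $A(C_n)$.
\end{letterthm}

The freedom in the links leaves enough room to carry out a Rips construction among $n$-gonal
complexes, and we do this in Section \ref{s:rips}.

\section{\bf Generalities about polygonal complexes}\label{s:general}

Fix an integer $n\ge5$, and let $\Delta$ be an $n$-gon whose sides are numbered cyclically by
$\Z/n$. An {\em $n$-gonal complex} is a connected 2-complex $Y$ with a map to $\Delta$ that
carries each closed cell homeomorphically onto a closed cell, subject to the condition
\begin{quote}
$(*)$\quad polygons with two consecutive edges in common are equal.
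\end{quote}
An edge of $Y$ has {\em type} $i$ if it maps to side $i$, and a vertex has type $\{i,i+1\}$ if
it maps to the corner where sides $i$ and $i+1$ meet. Connected covering spaces of $n$-gonal
complexes are $n$-gonal.

The link of a vertex is bipartite, and by $(*)$ it has no repeated edges, so it has no circuit
of length less than 4. Suppose that $Y$ is compact, and give each polygon the metric of a
regular right-angled hyperbolic $n$-gon. Then $Y$ is locally CAT$(-1)$ by the link condition
\cite[II.5]{BH}. Hence $\pi_1Y$ is torsion-free and hyperbolic.

\subsection{Hyperplanes}\label{ss:hyp}
Cut $\Delta$ into $n$ squares by drawing a {\em spoke} from its centre to the midpoint of each
side. Three edges of this subdivision are given type $i$: the spoke to side $i$, and the halves
of sides $i-1$ and $i+1$ that meet side $i$. Orient the half-sides from the corners to the
midpoints, and the spokes from the midpoints to the centre. Then opposite edges of a square have
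the same type and direction, and adjacent edges of a square have consecutive types.

Pull this structure back to an $n$-gonal complex $Y$ to get a square complex $Y^\square$. The
link of a centre is a circuit of length $n$, the link of a midpoint is a complete bipartite graph
$K_{2,d}$, and the links of the original vertices are unchanged. So if $\wY$ is the universal
cover, $\wY^\square$ is CAT$(0)$. Each of its hyperplanes has a well-defined type. Note that if
$e$ is an edge of $\wY$ of type $i$, and $v$ is its endpoint of type $\{i,j\}$, then the half of
$e$ at $v$ has type $j$. We write $s(e,v)$ for the hyperplane dual to this half-edge.

We use three standard facts about CAT$(0)$ cube complexes \cite{sageev,HW}. Distinct edges at a
vertex are dual to distinct hyperplanes. An edge path that crosses no hyperplane twice is a
geodesic in the 1-skeleton. The carrier of a hyperplane $s$ is a convex subcomplex isomorphic to
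$s\times[0,1]$.

\begin{lemma}\label{l:three}
Let $e_1e_2e_3$ be an edge path in $\wY$ whose edges have types $i-1,\,i,\,i+1$, and let $v$ and
$v'$ be the initial and terminal vertices of $e_2$. If $s(e_1,v)=s(e_3,v')$, then $e_1e_2e_3$
lies in the boundary of a polygon.
\end{lemma}

\begin{proof}
Let $s=s(e_1,v)$. It has type $i$, and its carrier contains $v$ and $v'$. The two halves of $e_2$
have types $i-1$ and $i+1$, so they form a geodesic from $v$ to $v'$ that does not cross $s$. By
convexity, $e_2$ lies in one side of the carrier. The product $e_2\times[0,1]$ consists of two
squares, which share an edge of type $i$ at the midpoint of $e_2$. This edge is a spoke, so the
two squares lie in a single polygon. Their edges dual to $s$ at $v$ and $v'$ must be the halves
of $e_1$ and $e_3$. Thus the polygon contains $e_1$, $e_2$ and $e_3$.
\end{proof}

\subsection{The complex of a polygon product}\label{ss:X}
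Let $\Pi=\Pi(G_1,\dots,G_n)$. The groups $G_i\times G_{i+1}$ are retracts of $\Pi$, so we may
regard them as subgroups. Define a complex $X$ as follows. Its polygons are the elements of
$\Pi$, its edges of type $i$ are the cosets $gG_i$, and its vertices of type $\{i,i+1\}$ are the
cosets $gG_iG_{i+1}$. Incidence is given by containment. Condition $(*)$ holds because
$G_i\cap G_{i+1}=1$. The complex $X$ is the development of a polygon of groups whose direct limit
is $\Pi$, so it is simply connected \cite[II.12]{BH}. (It is the usual right-angled building.)

\subsection{Embedded loops}
The next lemma is a form of Greendlinger's lemma. We include the short proof.

\begin{lemma}\label{l:shell}
Let $X$ be a simply connected $n$-gonal complex, and let $c$ be a closed edge path in $X$ that
traces out an embedded circle. Then $c$ has a subpath of length $n-2$ that lies in the boundary
of a polygon. (We do not allow cyclic permutation of $c$.)
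\end{lemma}

\begin{proof}
Let $D$ be a van Kampen diagram of least area for $c$. Since $c$ is embedded, $D$ is a topological
disc. We may assume that it has more than one face. Since $D$ is reduced and links in $X$ have no
circuits of length less than 4, every interior vertex of $D$ has valence at least 4.

Assign the angle $\pi$ to each corner at a vertex of valence 2, and $\pi/2$ to every other corner.
Then every vertex has non-positive curvature. A face with $k$ vertices of valence at least 3 has
curvature $2\pi-k\pi/2$. Each face has an interior edge, so $k\ge2$ and this curvature is at most
$\pi$. The total curvature is $2\pi$, so at least two faces have $k\le3$.

The boundary of such a face is divided into $k$ arcs by its vertices of valence at least 3. Each
arc is either a single interior edge or is contained in $\partial D$. Two adjacent arcs cannot both
lie in $\partial D$, since their common endpoint would have valence 2. As $k\le3$, any two of the
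arcs are adjacent. It follows that one arc lies in $\partial D$ and has length at least $n-2$. We
have found two such arcs with disjoint interiors, and one of them does not contain the basepoint of
$c$ in its interior.
\end{proof}

\section{\bf The Virtual Embedding Theorem}\label{s:embed}

\subsection{Background}
The standard way to map the fundamental group of a cube complex to a right-angled Artin group is to
label the hyperplanes by generators \cite{CW,HW}. One proves injectivity by showing that the
resulting map of cube complexes is a local isometry, and for this the graph of the Artin group must
record which hyperplanes cross. We use the same kind of labelling, but give all hyperplanes of type
$i$ labels in the single group $G_i$. Hyperplanes that do not cross may then receive commuting
labels, so we cannot expect a local isometry. Injectivity will come from Lemma \ref{l:shell}
instead.

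To separate the labels we need the following theorem.

\begin{thm}[Agol \cite{agol}, Haglund--Wise \cite{HW}]\label{t:agol}
If a hyperbolic group acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex, then each of
its quasiconvex subgroups is an intersection of subgroups of finite index. \qed
\end{thm}

For many polygonal complexes this separability was proved earlier by Wise \cite{wise02}. Haglund
\cite{haglund} used separability to compare uniform lattices in right-angled buildings with graph
products. In our language that is the case where the links of $Y$ are complete bipartite graphs of
the same sizes as those of $X$.

\subsection{Separating the hyperplanes}
Let $Y$ be a compact $n$-gonal complex and let $\G=\pi_1Y$. We measure distances in $\wY^\square$
with unit squares.

\begin{lemma}\label{l:sep}
There is a subgroup $H$ of finite index in $\G$ such that $d(s,hs)>3$ whenever $s$ is a hyperplane
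of $\wY^\square$, $h\in H$ and $hs\ne s$.
\end{lemma}

\begin{proof}
The stabilizer $\G_s$ acts cocompactly on the convex set $s$, so it is quasiconvex. Since $\G$ acts
properly, the set of $g\in\G$ with $gs\neq s$ and $d(s,gs)\le3$ is a finite union of double cosets
$\G_sg_j\G_s$, where $g_j\notin\G_s$. By Theorem \ref{t:agol} there is a normal subgroup $H_s$ of
finite index such that $H_s\G_s$ contains none of the $g_j$. Then $H_s$ meets none of these double
cosets. As $H_s$ is normal, it has the required property for every translate of $s$. Let $H$ be the
intersection of the $H_s$, as $s$ runs over representatives of the finitely many $\G$-orbits of
hyperplanes.
\end{proof}

\subsection{Proof of Theorem \ref{t:embed}}
Let $H$ be as in Lemma \ref{l:sep}, and let $q$ be the number of $H$-orbits of hyperplanes. Suppose
that each $G_i$ has at least $q$ elements, and put $\Pi=\Pi(G_1,\dots,G_n)$. Give each hyperplane
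$s$ of type $i$ a label $m(s)\in G_i$, in such a way that two hyperplanes of the same type have the
same label exactly when they lie in the same $H$-orbit. By Lemma \ref{l:sep},
\begin{equation}\label{e:sep}
\begin{array}{c}
\text{hyperplanes of the same type that have the same label}\\
\text{and are at distance at most 3 are equal.}
\end{array}
\end{equation}

Label each oriented edge of $\wY^\square$ with the label of the dual hyperplane. The two
hyperplanes through a square have consecutive types, so their labels commute, and the boundary of
the square spells the identity in $\Pi$. Since $\wY$ is simply connected, there is a function $\mu$
from the vertices of $\wY^\square$ to $\Pi$ such that
$$\mu(z')=\mu(z)\,m(s)$$
whenever there is an oriented edge from $z$ to $z'$ dual to $s$. Such a function is unique up to
left multiplication, and the labels are $H$-invariant. Hence there is a homomorphism
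$\phi:H\to\Pi$ with $\mu(hz)=\phi(h)\mu(z)$ for all $h$ and $z$. We shall prove that $\phi$ is
injective.

Let $X$ be the complex associated to $\Pi$ in Section \ref{ss:X}. For a vertex $v$ of $\wY$ of type
$\{i,j\}$, and an edge $e$ of type $i$ with midpoint $x_e$, define
$$f(v)=\mu(v)G_iG_j,\qquad f(e)=\mu(x_e)G_i .$$
If $v$ is an endpoint of $e$, then
\begin{equation}\label{e:edge}
f(e)=\mu(v)\,m(s(e,v))\,G_i,\qquad\text{with } m(s(e,v))\in G_j .
\end{equation}
So $f$ is a type-preserving map from the 1-skeleton of $\wY$ to that of $X$, and it is
$\phi$-equivariant.

\medskip
{\bf Claim 1:} {\em Distinct edges at a vertex of $\wY$ have distinct images under $f$.}

Suppose that $e$ and $e'$ are edges at $v$ with $f(e)=f(e')$. They have the same type $i$. Since
$G_i\cap G_j=1$, equation \eqref{e:edge} shows that $s(e,v)$ and $s(e',v)$ have the same label.
These hyperplanes are equal by \eqref{e:sep}, and therefore $e=e'$.

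\medskip
{\bf Claim 2:} {\em Let $\gamma$ be an edge path in $\wY$ without backtracking, of length $n-2$. If
$f(\gamma)$ lies in the boundary of a polygon of $X$, then $\gamma$ lies in the boundary of a
polygon of $\wY$.}

By Claim 1 the path $f(\gamma)$ does not backtrack. So, after reversing $\gamma$ if necessary, the
types of its edges increase by one at each step. Note that $n-2\ge3$. Consider three consecutive
edges $e_1,e_2,e_3$ of $\gamma$, of types $i-1,i,i+1$. Let $v$ and $v'$ be the initial and terminal
vertices of $e_2$, and put
$$s=s(e_1,v),\qquad s'=s(e_3,v'),\qquad g=\mu(x_{e_2}).$$
Both $s$ and $s'$ have type $i$, and $d(s,s')\le3$. The half of $e_2$ at $v$ has type $i-1$, so
$\mu(v)\in gG_{i-1}$. As $m(s)$ commutes with $G_{i-1}$, we get from \eqref{e:edge} that
$f(e_1)=g\,m(s)G_{i-1}$. In the same way $f(e_3)=g\,m(s')G_{i+1}$. Also $f(e_2)=gG_i$. Hence, as
subsets of $\Pi$,
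$$f(e_1)\cap f(e_2)=\{g\,m(s)\},\qquad f(e_2)\cap f(e_3)=\{g\,m(s')\}.$$
The three edges $f(e_1),f(e_2),f(e_3)$ lie in a common polygon, which is to say that the three
cosets have a common element. So $m(s)=m(s')$, and $s=s'$ by \eqref{e:sep}. Lemma \ref{l:three} now
shows that $e_1e_2e_3$ lies in a polygon of $\wY$. The polygons obtained from successive triples
share two consecutive edges, so by $(*)$ they are all equal. This proves Claim 2.

\medskip
Suppose now that $f$ identifies two distinct vertices of $\wY$. Choose such a pair at the least
possible distance in the 1-skeleton, and join them by a geodesic $\gamma$. By minimality and
Claim~1, the closed path $f(\gamma)$ traces out an embedded circle. By Lemma \ref{l:shell} and
Claim~2, some subpath of $\gamma$ of length $n-2$ lies in the boundary of a polygon of $\wY$. The
rest of that boundary is a path of length $2<n-2$ with the same endpoints. This contradicts the
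choice of $\gamma$ as a geodesic.

Thus $f$ is injective on vertices. If $\phi(h)=1$ and $v$ is any vertex, then $f(hv)=f(v)$, so
$hv=v$. Since $H$ acts freely, $h=1$. \qed

\section{\bf Finitely generated normal subgroups}\label{s:rips}

The idea of adding relations that force a finitely generated subgroup to be normal is due to Rips
\cite{rips}. Wise \cite{wise98} adapted it to complexes of right-angled hyperbolic pentagons, using
words with no repeated two-letter subwords. We need a version in which every relator has length
exactly $n$ and uses each type of edge once.

\begin{prop}\label{p:rips}
For every $n\ge5$ and every finitely presented group $Q$, there is a compact $n$-gonal complex $Y$
and an epimorphism $\pi_1Y\to Q$ with finitely generated kernel.
\end{prop}

\begin{proof}
Choose a finite generating set $S=S^{-1}$ for $Q$, with $1\in S$, such that $Q$ is defined by the
relations $st=u$ that hold among the elements of $S$. (Start with any finite presentation and adjoin
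the prefixes of the relators.) Let
$$\Sigma=\{(s_1,\dots,s_n)\in S^n\mid s_1\cdots s_n=1\text{ in }Q\}.$$
Choose a prime $p>\max(n,2|\Sigma|)$. To each $\sigma\in\Sigma$ assign two residues mod $p$, called
its {\em slopes}, in such a way that all $2|\Sigma|$ slopes are distinct.

The complex $Y$ has vertices $v_i$ $(i\in\Z/n)$. For each $i\in\Z/n$, $s\in S$ and $a\in\Z/p$ it has
an edge $e_i(s,a)$ of type $i$, from $v_{i-1}$ to $v_i$. For each $\sigma=(s_1,\dots,s_n)\in\Sigma$,
each slope $\kappa$ of $\sigma$ and each $a\in\Z/p$, we attach a polygon along the loop
\begin{equation}\label{e:poly}
e_1(s_1,a+\kappa)\;e_2(s_2,a+2\kappa)\;\cdots\;e_n(s_n,a+n\kappa).
\end{equation}
In this loop, the second coordinates of the edges of types $i+1$ and $i$ differ by $\kappa$ if $i<n$,
and by $(1-n)\kappa$ if $i=n$. Since $p>n$, two consecutive edges determine $\kappa$, and hence
$\sigma$ and $a$. So $Y$ is an $n$-gonal complex.

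Collapse the maximal tree formed by $e_1(1,0),\dots,e_{n-1}(1,0)$. Then $\G=\pi_1Y$ is generated by
the edges, subject to the relators \eqref{e:poly} and the relations $e_i(1,0)=1$ for $1\le i<n$. There
is an epimorphism $\pi:\G\to Q$ sending $e_i(s,a)$ to $s$. Let $N\le\ker\pi$ be the subgroup generated
by the finitely many elements $e_i(1,a)$. We shall show that $N=\ker\pi$.

Fix $s\in S$ and $i\in\Z/n$. Consider first the element of $\Sigma$ that has $s$ in position $i$,
$s^{-1}$ in position $i+1$, and $1$ elsewhere. Its relators, cyclically permuted, show that
$$N\,e_i(s,a)=N\,e_{i+1}(s^{-1},a+\delta)^{-1}$$
for all $a$ and for two distinct values of $\delta$, one for each slope. The difference of these two
values generates $\Z/p$. Hence there is a single coset $C_i(s)$ with
\begin{equation}\label{e:coset}
N\,e_i(s,a)=C_i(s)=N\,e_{i+1}(s^{-1},b)^{-1}\qquad\text{for all }a,b\in\Z/p .
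\end{equation}

Next consider the element of $\Sigma$ that has $s$ in position $i$, $s^{-1}$ in position $i+2$, and
$1$ elsewhere. For each $a$, one of its relators shows that
$$e_i(s,a')\;e_{i+1}(1,a)\;e_{i+2}(s^{-1},a'')\in N$$
for some $a'$ and $a''$. By \eqref{e:coset} this says that
\begin{equation}\label{e:shift}
C_i(s)\,e_{i+1}(1,a)=C_{i+1}(s)\qquad\text{for all }i\text{ and }a.
\end{equation}
Taking $a=0$ and $i=0,\dots,n-2$, we see that $C_i(s)$ does not depend on $i$. Call it $C(s)$. Then
\eqref{e:shift} says that $C(s)N=C(s)$. So every $x\in C(s)$ satisfies $NxN=Nx$, that is,
$xNx^{-1}\subseteq N$. By \eqref{e:coset}, each generator of $\G$ and each inverse of a generator lies
in some $C(s)$. Therefore $N$ is normal.

The group $\G/N$ is generated by the elements $C(s)$. These satisfy $C(1)=1$, and
$C(s_1)\cdots C(s_n)=1$ whenever $(s_1,\dots,s_n)\in\Sigma$. In particular $C(s^{-1})=C(s)^{-1}$, and
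$C(s)C(t)=C(u)$ whenever $st=u$. So $s\mapsto C(s)$ defines an epimorphism $Q\to\G/N$, and its
composition with the map induced by $\pi$ is the identity of $Q$. Thus $N=\ker\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rips}]
Take $\pi:\pi_1Y\to Q$ as in Proposition \ref{p:rips}, and let $H\le\pi_1Y$ and $q$ be given by Theorem
\ref{t:embed}. Then $H$ is torsion-free and hyperbolic, and $Q_0=\pi(H)$ has finite index in $Q$. The
group $N=H\cap\ker\pi$ has finite index in $\ker\pi$, so it is finitely generated.
\end{proof}

If we do not insist that the subgroup be hyperbolic, there is no need to pass to finite index.

\begin{cly}
Let $n\ge5$. A finitely generated group is isomorphic to $G/N$, for some finitely generated subgroups
$N\lhd G$ of $A(C_n)$, if and only if it is recursively presented.
\end{cly}

\begin{proof}
Such a quotient is recursively presented because $A(C_n)$ is finitely presented. Conversely, a finitely
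generated, recursively presented group embeds in a finitely presented group \cite{higman}, and hence in
a finitely presented group $Q$ with no proper subgroups of finite index \cite{bridson98}. Apply Theorem
\ref{t:rips} to $Q$, and let $G$ be the preimage in $H$ of the given group.
\end{proof}

\section{\bf Decision problems for finitely generated subgroups}\label{s:decide}

The {\em membership problem} for a subgroup $U$ of a finitely generated group $A$ asks for an algorithm
that decides which words in the generators of $A$ represent elements of $U$. In the {\em uniform}
membership problem, a finite generating set for $U$ is part of the input. If the membership problem for
$U$ in $A$ is unsolvable, then it is also unsolvable in every finitely generated group that contains $A$.

\subsection{Polygon products}
Collins and Miller \cite{CM} constructed a group $Q$ that has a finite 2-dimensional classifying space
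and an unsolvable word problem. Fix $n\ge5$ and apply Theorem \ref{t:rips} to $Q$. We obtain
\begin{equation}\label{e:ses}
1\to N\to H\overset{\pi}\to Q_0\to1 ,
\end{equation}
where $Q_0$ again has a finite classifying space and an unsolvable word problem. In particular $Q_0$ is
torsion-free, and $N\ne1$ because $H$ has a solvable word problem. The next proposition is a standard
consequence (cf.~\cite{rips,BBMS}).

\begin{prop}\label{p:N}
The membership problem for $N$ in $H$ and the conjugacy problem for $N$ are unsolvable. The centralizer
in $H$ of each non-trivial element of $N$ is contained in $N$.
\end{prop}

\begin{proof}
A word represents an element of $N$ if and only if its image in $Q_0$ is trivial, so the membership
problem is unsolvable. Let $1\neq a\in N$. As $H$ is torsion-free and hyperbolic, the centralizer of $a$
is a cyclic group $\langle b\rangle$. Some non-trivial power of $b$ lies in $N$, and $Q_0$ is
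torsion-free, so $b\in N$.

Given $h\in H$, we can find a word in the generators of $N$ that represents $hah^{-1}$, by enumerating
words and using the solution to the word problem in $H$. The elements of $H$ that conjugate $a$ to
$hah^{-1}$ form the coset $h\langle b\rangle$. So $a$ and $hah^{-1}$ are conjugate in $N$ if and only if
$h\in N$.
\end{proof}

This proves part (1) of Corollary \ref{c:braid}. It also shows that, for each $n\ge5$, every polygon
product of $n$ sufficiently large finite groups has a finitely generated subgroup with unsolvable
membership and conjugacy problems.

\subsection{Braid groups and mapping class groups}\label{ss:mcg}
We use the following theorem of Koberda \cite{koberda}. Given finitely many pairwise non-isotopic
essential simple closed curves on an orientable surface of finite type and negative Euler characteristic,
sufficiently high powers of the Dehn twists in these curves generate a right-angled Artin group. Its
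defining graph has a vertex for each curve, and an edge for each pair of curves that can be made disjoint.

\begin{proof}[Proof of Corollary \ref{c:braid}]
It is enough to embed $A(C_5)$ in each of the groups in (2), (3) and (4). These embeddings are well known.
Write $S_{g,p}$ for the surface of genus $g$ with $p$ punctures.

Place the punctures of $S_{0,5}$ at the vertices of a convex pentagon, and surround each side of the
pentagon by a curve. The disjointness graph of these five curves is $C_5$. So $A(C_5)$ embeds in the pure
mapping class group of $S_{0,5}$. The pure braid group on $k\geq 2$ strands is the direct product of $\Z$
and the pure mapping class group of $S_{0,k+1}$ \cite[Chapter 9]{FM}. Hence $A(C_5)$ embeds in $B_4$.
Since $A(C_5)$ has trivial centre, it embeds in $B_4/Z(B_4)$, which is isomorphic to a subgroup of index 2
in $\Aut(F_2)$ \cite{DFG}.

The curve complex of $S_{1,2}$ is isomorphic to that of $S_{0,5}$ \cite{luo}, so $S_{1,2}$ also carries
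five curves with disjointness graph $C_5$. Finally, if $3g+p\ge5$, then a pants decomposition of $S_{g,p}$
has at least two curves. Deleting two curves that lie on a common pair of pants leaves an essential
subsurface whose interior is $S_{0,5}$ or $S_{1,2}$.
\end{proof}

\subsection{Artin groups}
Let $\La$ be a finite simplicial graph whose edges are labelled by integers $m\ge2$. The Artin group
$A_\La$ is generated by the vertices of $\La$, with a relation $aba\cdots=bab\cdots$, having $m$ letters on
each side, for each edge $ab$ labelled $m$. We call an edge {\em large} if $m\ge3$. The Artin group of an
induced subgraph embeds in $A_\La$ \cite{lek}. Say that $\La$ is {\em obstructed} if it has an induced
subgraph of one of the following kinds:
\begin{enumerate}
\item[(a)] a cycle of length at least 4;
\item[(b)] a triangle with at least two large edges;
\item[(c)] four vertices $a,b,c,d$, where each of $a,b$ is joined to each of $c,d$ by an edge labelled 2,
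but neither $a,b$ nor $c,d$ are joined by an edge labelled 2.
\end{enumerate}
These are the obstructions to coherence found by Droms \cite{droms}, Gordon \cite{gordon} and Wise
\cite{wise13}.

\begin{lemma}\label{l:obstructed}
If $\La$ is obstructed, then $A_\La$ contains $A(C_n)$ for some $n\ge4$.
\end{lemma}

\begin{proof}
We may assume that $\La$ is one of the listed graphs. In case (c), the group is a direct product of two
groups that contain $F_2$, so it contains $A(C_4)$.

In cases (a) and (b), the group is either 2-dimensional or of spherical type with three generators. For
each large edge $e$, let $z_e$ generate the centre of the Artin group of $e$. Jankiewicz and Schreve
\cite{JS} proved the Generalized Tits Conjecture for all 2-dimensional Artin groups, and for all Artin
groups of spherical type without factors of type $E_6,E_7,E_8$. For our graphs, their theorem says that
suitable powers of the standard generators and the $z_e$ generate a right-angled Artin group with only the
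evident relations: the ends of an edge labelled 2 commute, and $z_e$ commutes with the ends of $e$. The
graph of this group is obtained from $\La$ by subdividing each large edge, so it is a cycle of length at
least 4.
\end{proof}

For the remaining graphs we use the following criterion.

\begin{thm}[Kapovich--Weidmann--Miasnikov {\cite[\S5]{KWM}}]\label{t:kwm}
Consider a finite graph of groups whose edge groups are finitely generated abelian and whose vertex groups
are finitely presented, with solvable uniform membership problem. Suppose that for each vertex group $V$
and each incident edge group $E$ there are algorithms which, given $g\in V$ and a finite generating set for
a subgroup $U\le V$,
\begin{enumerate}
\item decide whether $U\cap gE$ is empty, and find an element of it if it is not;
\item find a finite generating set for $U\cap E$.
\end{enumerate}
Then the fundamental group of the graph of groups has solvable uniform membership problem. \qed
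\end{thm}

\begin{lemma}\label{l:central}
Let $V$ be a finitely generated group with a central subgroup $Z\cong\Z^l$ such that $V/Z$ is virtually
free. Let $E=\langle c\rangle E_0$, where $c\in V$ and $E_0\le Z$. Then algorithms (1) and (2) exist for $V$
and $E$. Taking $E=1$, the uniform membership problem in $V$ is solvable.
\end{lemma}

\begin{proof}
Use bars to denote images in $V/Z$. Since this group is virtually free, we can compute a finite presentation
for $\overline U$ on the given generators. The values of its relators in $V$ generate $U\cap Z$. For the same
reason we can compute the set
$$J(g)=\{j\in\Z\mid \bar g\,\bar c^{\,j}\in\overline U\}.$$
It is either empty, in which case $U\cap gE$ is empty, or a coset $j_0+d\Z$ of the subgroup $J(1)=d\Z$. In
the latter case, find $u_0,u_1\in U$ and $z_0,z_1\in Z$ with $gc^{j_0}=u_0z_0$ and $c^d=u_1z_1$. For $k\in\Z$
and $e\in E_0$ we have
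$$g\,c^{\,j_0+dk}e\in U\quad\Longleftrightarrow\quad z_0z_1^ke\in U\cap Z .$$
This is a system of linear equations over $\Z$ in $(k,e)$. Solving it gives (1), and the case $g=1$, $j_0=0$
gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:artin}]
Suppose first that $\La$ is obstructed. By Lemma \ref{l:obstructed}, $A_\La$ contains some $A(C_n)$ with
$n\ge4$. This subgroup is incoherent \cite{droms}. It has a finitely generated subgroup with unsolvable
membership problem, by \cite{mih} if $n=4$ and by Corollary \ref{c:braid} if $n\ge5$. So all four conditions
fail.

Suppose now that $\La$ is not obstructed. A complete subgraph of $\La$ has at most one large edge. Indeed two
adjacent large edges would give (b), and in the absence of (b) two disjoint ones would give (c). So the Artin
group $V$ of a complete subgraph is either free abelian or the product of a free abelian group with the Artin
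group of one large edge. In both cases $V$ has finitely generated free abelian centre $Z$, and $V/Z$ is
virtually free.

Since (a) does not occur, $\La$ is chordal. Hence $A_\La$ is the fundamental group of a tree of groups, in
which the vertex groups are the Artin groups of the maximal complete subgraphs and each edge group is the
Artin group of an intersection $K\cap K'$ of two of these subgraphs. Such an intersection contains no large
edge. For if it contained a large edge $ab$, we could choose distinct non-adjacent vertices $c\in K$ and
$d\in K'$, by maximality, and $a,b,c,d$ would give (c). So each edge group is free abelian, and it is
generated by central elements of an incident vertex group together with at most one further element.

Lemma \ref{l:central} and Theorem \ref{t:kwm} now show that (2) holds, and hence (1). Condition (4) follows
from (1) as in the first paragraph. Finally, the vertex groups are coherent and all subgroups of the edge
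groups are finitely generated, so $A_\La$ is coherent by \cite{KS}.
\end{proof}

\section{\bf Finitely presented subdirect products}\label{s:fp}

We pass from finitely generated to finitely presented subgroups by the fibre product method of \cite{BBMS}.
The form that we need is the following; see \cite[\S2.2]{BM} and \cite{BHMS}.

\begin{thm}[Asymmetric 1-2-3 Theorem]\label{t:123}
Let $p_1:\G_1\to Q$ and $p_2:\G_2\to Q$ be epimorphisms of finitely presented groups. If $\ker p_1$ is
finitely generated and $Q$ has a classifying space with finite $3$-skeleton, then
$\{(x,y)\mid p_1(x)=p_2(y)\}\le\G_1\times\G_2$ is finitely presented. \qed
\end{thm}

\begin{proof}[Proof of Theorem \ref{t:fp}]
Take the exact sequence \eqref{e:ses}, with $H\le A(C_n)$. Choose a finitely generated subgroup $F\le F_2$ and
an epimorphism $\rho:F\to Q_0$, and let
$$P=\{(h,x)\in H\times F\mid \pi(h)=\rho(x)\}.$$
This subdirect product of $H$ and $F$ is finitely presented, by Theorem \ref{t:123}. Since $(h,1)\in P$ if and
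only if $h\in N$, its membership problem is unsolvable.

The group $Q_0$ is not free, so we can choose non-trivial elements $a\in N$ and $c\in\ker\rho$. The centralizer
of $a$ in $H$ lies in $N$ by Proposition \ref{p:N}. By the same argument, the centralizer of $c$ in $F$ lies in
$\ker\rho$. Given $h\in H$, we can find a word in the generators of $P$ that represents $(hah^{-1},c)$. Every
element of $H\times F$ that conjugates $(a,c)$ to $(hah^{-1},c)$ lies in $hN\times\ker\rho$, and $(h,1)$ is one
such element. Therefore the two are conjugate in $P$ if and only if $h\in N$. So the conjugacy problem for $P$
is unsolvable.

It remains to embed $A(C_5)\times F_2$ in the other groups. For $\Aut(F_4)$, use the subgroup
$\Aut(F_2)\times\Aut(F_2)$. The surface $S_{0,7}$ can be cut along one curve into copies of $S_{0,5}$ and
$S_{0,4}$. A closed surface of genus $g\ge3$ can be cut along two curves into copies of $S_{1,2}$, $S_{1,1}$ and
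$S_{g-2,1}$. In each case take five curves with disjointness graph $C_5$ in the first piece, and two essentially
intersecting curves in the second. By Koberda's theorem, high powers of the seven Dehn twists generate
$A(C_5)\times F_2$. As in Section \ref{ss:mcg}, the pure mapping class group of $S_{0,7}$ embeds in $B_6$.
\end{proof}

\begin{remark}
The group $A(C_n)\times F_2$ has a 3-dimensional Salvetti complex, and for the conjugacy problem this dimension
is the least possible. Indeed a finitely presented subgroup of a 2-dimensional right-angled Artin group is the
fundamental group of a compact non-positively curved complex, so its conjugacy problem is solvable
\cite[II.5 and III.$\Gamma$.1]{BH}.
\end{remark}

\begin{remark}
The proof of Theorem \ref{t:fp} applies equally to $\Pi\times F_2$, where $\Pi$ is a polygon product of $n\ge5$
sufficiently large finite groups. When the finite groups have order 2, the group $\Pi\times F_2$ is virtually the
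product of a surface group and a free group, which is the setting of \cite{BM}. So the algorithmic tameness found
there is lost when the tessellation of the hyperbolic plane by right-angled polygons is replaced by a
sufficiently thick building.
\end{remark}

The subgroups that we have used to prove Corollary \ref{c:braid} are not finitely presented, and our methods do
not decide the following.

\begin{qu}
Does every finitely presented subgroup of $A(C_5)$, or of $B_4$, have a solvable membership problem?
\end{qu}

\begin{thebibliography}{99}

\bibitem{agol} I.~Agol, {\em The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and
J.~Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{akimenkov} A.~M.~Akimenkov, {\em Subgroups of the braid group $B_4$}, Mat. Zametki {\bf 50} (1991),
no.~6, 3--13.

\bibitem{BBMS} G.~Baumslag, M.~R.~Bridson, C.~F.~Miller~III and H.~Short, {\em Fibre products, non-positive
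curvature, and decision problems}, Comment. Math. Helv. {\bf 75} (2000), 457--477.

\bibitem{bridson98} M.~R.~Bridson, {\em Controlled embeddings into groups that have no non-trivial finite
quotients}, Geom. Topol. Monogr. {\bf 1} (1998), 99--116.

\bibitem{bridson13} M.~R.~Bridson, {\em On the subgroups of right-angled Artin groups and mapping class groups},
Math. Res. Lett. {\bf 20} (2013), 203--212.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BHMS} M.~R.~Bridson, J.~Howie, C.~F.~Miller~III and H.~Short, {\em On the finite presentation of
subdirect products and the nature of residually free groups}, Amer. J. Math. {\bf 135} (2013), 891--933.

\bibitem{BM} M.~R.~Bridson and C.~F.~Miller~III, {\em Structure and finiteness properties of subdirect products
of groups}, Proc. London Math. Soc. {\bf 98} (2009), 631--651.

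\bibitem{CS} T.~Cohen and M.~Shusterman, {\em Virtual surjection and the $n$-$(n+1)$-$(n+2)$ theorem for discrete
groups}, arXiv:2607.18079.

\bibitem{CM} D.~J.~Collins and C.~F.~Miller~III, {\em The word problem in groups of cohomological dimension 2},
in Groups St Andrews 1997 in Bath, I, London Math. Soc. Lecture Note Ser. 260, 1999, 211--218.

\bibitem{CW} J.~Crisp and B.~Wiest, {\em Embeddings of graph braid and surface groups in right-angled Artin groups
and braid groups}, Algebr. Geom. Topol. {\bf 4} (2004), 439--472.

\bibitem{droms} C.~Droms, {\em Graph groups, coherence, and three-manifolds}, J. Algebra {\bf 106} (1987),
484--489.

\bibitem{DFG} J.~L.~Dyer, E.~Formanek and E.~K.~Grossman, {\em On the linearity of automorphism groups of free
groups}, Arch. Math. {\bf 38} (1982), 404--409.

\bibitem{FM} B.~Farb and D.~Margalit, {\em A primer on mapping class groups}, Princeton Univ. Press, 2012.

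\bibitem{gordon} C.~McA.~Gordon, {\em Artin groups, 3-manifolds and coherence}, Bol. Soc. Mat. Mexicana {\bf 10}
(2004), 193--198.

\bibitem{GN} R.~D.~Gray and C.-F.~Nyberg-Brodda, {\em Membership problems in braid groups and Artin groups},
arXiv:2409.11335.

\bibitem{haglund} F.~Haglund, {\em Commensurability and separability of quasiconvex subgroups}, Algebr. Geom.
Topol. {\bf 6} (2006), 949--1024.

\bibitem{HW} F.~Haglund and D.~T.~Wise, {\em Special cube complexes}, Geom. Funct. Anal. {\bf 17} (2008),
1551--1620.

\bibitem{higman} G.~Higman, {\em Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A {\bf 262} (1961),
455--475.

\bibitem{JS} K.~Jankiewicz and K.~Schreve, {\em Right-angled Artin subgroups of Artin groups}, J. London Math. Soc.
{\bf 106} (2022), 818--854.

\bibitem{kambites} M.~Kambites, {\em On commuting elements and embeddings of graph groups and monoids}, Proc. Edinb.
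Math. Soc. {\bf 52} (2009), 155--170.

\bibitem{KWM} I.~Kapovich, R.~Weidmann and A.~Miasnikov, {\em Foldings, graphs of groups and the membership problem},
Internat. J. Algebra Comput. {\bf 15} (2005), 95--128.

\bibitem{KS} A.~Karrass and D.~Solitar, {\em The subgroups of a free product of two groups with an amalgamated
subgroup}, Trans. Amer. Math. Soc. {\bf 150} (1970), 227--255.

\bibitem{koberda} T.~Koberda, {\em Right-angled Artin groups and a generalized isomorphism problem for finitely
generated subgroups of mapping class groups}, Geom. Funct. Anal. {\bf 22} (2012), 1541--1590.

\bibitem{lek} H.~van der Lek, {\em The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem{LS} M.~Lohrey and B.~Steinberg, {\em The submonoid and rational subset membership problems for graph groups},
J. Algebra {\bf 320} (2008), 728--755.

\bibitem{luo} F.~Luo, {\em Automorphisms of the complex of curves}, Topology {\bf 39} (2000), 283--298.

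\bibitem{makanina} T.~A.~Makanina, {\em The occurrence problem for the braid group $B_{n+1}$ with $n+1\ge5$}, Mat.
Zametki {\bf 29} (1981), 31--33.

\bibitem{mih} K.~A.~Mihailova, {\em The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR
{\bf 119} (1958), 1103--1105.

\bibitem{miller} C.~F.~Miller~III, {\em On group-theoretic decision problems and their classification}, Ann. of Math.
Studies 68, Princeton Univ. Press, 1971.

\bibitem{rips} E.~Rips, {\em Subgroups of small cancellation groups}, Bull. London Math. Soc. {\bf 14} (1982), 45--47.

\bibitem{sageev} M.~Sageev, {\em Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc.
{\bf 71} (1995), 585--617.

\bibitem{wise98} D.~T.~Wise, {\em Incoherent negatively curved groups}, Proc. Amer. Math. Soc. {\bf 126} (1998),
957--964.

\bibitem{wise02} D.~T.~Wise, {\em The residual finiteness of negatively curved polygons of finite groups}, Invent. Math.
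{\bf 149} (2002), 579--617.

\bibitem{wise13} D.~T.~Wise, {\em The last incoherent Artin group}, Proc. Amer. Math. Soc. {\bf 141} (2013), 139--149.

\end{thebibliography}

\end{document}
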